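\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\H}{\mathbb{H}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\g}{\gamma}
\newcommand{\G}{\Gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\boF}{\mathcal{F}}
\newcommand{\boG}{\mathcal{G}}
\newcommand{\boL}{\mathcal{L}}
\newcommand{\boM}{\mathcal{M}}
\newcommand{\boR}{\mathcal{R}}
\newcommand{\PSL}{\mathrm{PSL}_2(\R)}
\newcommand{\tSL}{\widetilde{\mathrm{PSL}}_2(\R)}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Ric}{Ric}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}[theorem]{Claim}

\title{Periodic minimal foliations of $\H^2\times\R$\\ and minimal foliations of Seifert manifolds}
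\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}

A codimension one foliation of a Riemannian manifold will be called minimal when its leaves have zero mean curvature; the word never has its dynamical meaning here. We study the minimal foliations of $\H^2\times\R$ which are invariant by a cocompact group of isometries, and more generally those of any closed manifold carrying a locally free isometric circle action. As an application we answer a question about periodic minimal surfaces in $\H^2\times\R$.

The Euclidean picture is rigid. A minimal foliation of a flat $3$-torus lifts to a family of parallel planes. Also, a properly embedded minimal surface of finite topology in $\T\times\R$, $\T$ a flat $2$-torus, has finite total curvature, by Meeks and Rosenberg \cite{MeRo1}. Mazet, Rodr\'\i guez and Rosenberg \cite{MaRoRo} asked what becomes of this theorem for complete embedded minimal surfaces of finite topology in $M\times\R$, where $M$ is a closed hyperbolic surface. If the surface is proper, it has linear area growth \cite{MeRo2}, and hence finite total curvature. We will see that completeness is not enough. The reason is that $M\times\S^1$ has an infinite dimensional space of minimal foliations.

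In Section~\ref{sec:class} we state the classification of these foliations (Theorem~\ref{thm:main}). Let $P$ be a closed Riemannian manifold, of any dimension, with a locally free isometric circle action. The main examples are $M\times\S^1$ and the Seifert manifolds modelled on $\H^2\times\R$ or $\tSL$. A foliation transverse to the orbits determines an action of $\pi_1(P)$ on the line, its holonomy, in which the class of an orbit acts as the unit translation. We prove that \emph{every such action by homeomorphisms is semiconjugate to the holonomy of a minimal foliation, and this foliation is unique up to the circle action}. Every minimal foliation with no leaf tangent to the orbits arises in this way. In particular, the moduli space of these foliations does not depend on the invariant metric.

By a theorem of Sullivan \cite{Sul}, a smooth taut foliation is minimal for some metric, which is built from the foliation. Deciding for which metrics it can be isotoped to a minimal one is a problem in Calegari's list \cite{Cal}. Our theorem shows that \emph{a foliation with dense leaves which is transverse to a Killing field is isotopic to a minimal foliation for the given metric} (Corollary~\ref{cor:isotopy}).

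The closest earlier results are of two kinds. On tori, Moser \cite{Mos} and Bangert \cite{Ban} constructed minimal laminations with prescribed slope. There the group is abelian, and one can start from compact minimizers. For the actions considered here there is in general no compact leaf and no invariant transverse measure, so there is no total area to minimize. For arbitrary finitely generated groups there is a linear theory, going back to the harmonic measures of Garnett \cite{Gar}. In particular, Deroin, Kleptsyn, Navas and Parwani \cite{DKNP} showed that an action on the line without fixed point is semiconjugate to one whose orbits are harmonic for a random walk. Theorem~\ref{thm:main} is a nonlinear counterpart of that result.

The foliations are constructed in Section~\ref{sec:constr}. We add a small zero order term to the minimal surface equation, as in the homogenization method of Lions, Papanicolaou and Varadhan \cite{LPV}, and solve it leaf by leaf. The main point is an area estimate which survives when this term is removed. It comes from the divergence theorem applied to the normal field of the whole foliation, averaged along the orbits.

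Finally, in Section~\ref{sec:examples}, we return to dimension three. We prove that \emph{$M\times\R$ is foliated by complete embedded minimal surfaces of finite topology, all of them dense and of infinite total curvature}; all but countably many are planes (Theorem~\ref{thm:MxR}). Non-proper minimal planes in $\H^2\times\R$ were found by Rodr\'\i guez and Tinaglia \cite{RoTi}; ours are of a different nature, since they lift to entire graphs. We also prove that a geometric Seifert rational homology sphere over $\S^2$ with infinite fundamental group has a co-oriented minimal foliation if and only if it is not an L-space.


\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}\label{subsec:notation}

Let $P$ be a closed connected Riemannian manifold with an isometric action of $\S^1=\R/\Z$, generated by a Killing field $\xi$ without zeros. Let $X$ be the universal cover of $P$ and $\G=\pi_1(P)$. The flow of $\xi$ on $X$ is denoted by $T(c)$, $c\in\R$, and its elements are called vertical translations. They commute with $\G$, and $T(1)$ is a central element of $\G$.

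\emph{We assume that $T(1)$ has infinite order.} This is necessary for the existence of a foliation transverse to $\xi$. Indeed, otherwise $X$ would be a Seifert fibration over a simply connected orbifold. A leaf would cover this orbifold, hence be a section, and $X$ would be a product with a circle.

The action of $\R$ on $X$ is then free and proper. So we can write $X=B\times\R$, with coordinates $(x,t)$ and $\xi=\partial_t$, and the metric is
\[
g_B+|\xi|^2(dt-b)^2
\]
for a metric $g_B$ and a $1$-form $b$ on the simply connected manifold $B$. The volume element of $X$ is $d\mu\,dt$, where $d\mu=|\xi|\,d\mathrm{vol}_B$. We fix a point $x_0\in B$.

The group $\bar\G=\G/\langle T(1)\rangle$ acts on $B$ properly, cocompactly and by isometries. We fix a smooth function $\chi\geq0$ on $B$, with compact support, such that the functions $\chi_\g=\chi\circ\g^{-1}$, $\g\in\bar\G$, have sum $1$. If $Y$ is a bounded measurable $\bar\G$-invariant vector field on $B$, then
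\begin{equation}\label{eq:unfold}
\int_B d\chi(Y)\,d\mu=\sum_\g\int_B\chi_\g\,d\chi(Y)\,d\mu
=\sum_\g\int_B\chi\,d\chi_{\g^{-1}}(Y)\,d\mu=0 .
\end{equation}

The example to keep in mind is $P=M\times\S^1$, where $X=\H^2\times\R$, $b=0$ and $\G=\pi_1(M)\times\Z$. Throughout, $M$ is a closed orientable hyperbolic surface, and ``embedded'' means injectively immersed.

\subsection{Killing graphs}

If a hypersurface has unit normal $N$, we call $H=\Div N$ its mean curvature and $\nu=\langle N,\xi\rangle$ its angle function. Since $\xi$ is a Killing field,
\begin{equation}\label{eq:jacobi}
\Delta\nu+q\nu=\xi^\top(H),\qquad q=|A|^2+\Ric(N,N),
\end{equation}
where $A$ is the second fundamental form and $\xi^\top$ the tangential part of $\xi$.

We identify a function $u$ on $B$ with its graph in $X$, oriented so that $\nu>0$. Set $Du=du-b$ and $W=(|\xi|^{-2}+|Du|^2)^{1/2}$. Then $N=\nabla(t-u)/W$ and $\nu=1/W$, and the mean curvature is
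\[
H[u]=-\Div_\mu\Big(\frac{Du}{W}\Big),
\]
the divergence being taken with respect to $\mu$. For two graphs we get
\begin{equation}\label{eq:diff}
H[u]-H[v]=-\Div_\mu\big(a\,\nabla(u-v)\big),
\end{equation}
where $a$ is a field of positive symmetric endomorphisms determined by $Du$ and $Dv$. It is bounded and uniformly positive when $|Du|$ and $|Dv|$ are bounded. In particular, two entire minimal graphs $u\leq v$ are disjoint or equal.

The image of the graph $u$ by $\g\in\G$ is a graph $\g\cdot u$, and
\[
\g\cdot u-\g\cdot v=(u-v)\circ\g^{-1},\qquad |D(\g\cdot u)|=|Du|\circ\g^{-1}.
\]

The following interior gradient estimate is proved in Appendix~\ref{app:gradient}.

\begin{proposition}\label{prop:gradient}
Let $U\subset B$ be a closed coordinate ball and $u$ a smooth function on $U$ with oscillation at most $m$. Assume that the mean curvature of its graph is the restriction of a smooth function $g$ on $U\times\R$ with $\partial_tg\leq0$, and that $|g|+|\nabla g|\leq\Lambda$ along the graph. Then $|Du|\leq C(U,m,\Lambda)$ at the center of $U$.
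\end{proposition}

Once the gradient is bounded, the equation is uniformly elliptic and the higher derivatives are controlled by the usual interior estimates \cite{GiTr}. So entire minimal graphs which are locally uniformly bounded form a precompact set of $C^\infty_{loc}(B)$.

\subsection{Foliations and their holonomy}

Our foliations have codimension one and are smooth along the leaves, but only continuous transversally. This means that, in suitable smooth local coordinates $(y,z)$, the leaves are graphs $z=k(y,s)$, where $k$ is increasing in $s$, and $k$ and all its $y$-derivatives are continuous in $(y,s)$. The unit normal $N$ and the mean curvature $H$ of the leaves are then continuous, and
\begin{equation}\label{eq:div}
\Div N=H\qquad\text{in the ambient manifold,}
\end{equation}
in the sense of distributions. This is clear for a smooth foliation. In general, mollifying $k$ in $s$ gives smooth local foliations whose normals and mean curvatures converge uniformly to $N$ and $H$. Thus the divergence theorem applies to $N$.

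A leaf is \emph{vertical} if it is everywhere tangent to $\xi$. A foliation of $P$ is \emph{transverse} if it is everywhere transverse to $\xi$. In that case $\nu$ is bounded below, so each leaf of the lifted foliation covers $B$ and is an entire graph. We make no distinction between a foliation of $P$ and its lift to $X$.

Let $\boR$ be the set of homomorphisms
\[
\rho:\G\to\mathrm{Homeo}^+(\R)\qquad\text{such that}\qquad \rho(T(1))(s)=s+1,
\]
with the topology of uniform convergence of each $\rho(\g)$. If $\boF$ is a transverse foliation, we label its leaves by their height over $x_0$. The action of $\G$ on the leaves then becomes an element $\rho_\boF$ of $\boR$, the \emph{holonomy} of $\boF$. A leaf is dense in $P$ exactly when the corresponding orbit is dense in $\R$.

We say that $\rho_0,\rho_1\in\boR$ are \emph{semiconjugate}, and write $\rho_0\sim\rho_1$, if there is a nondecreasing map $\psi:\R\to\R$, not necessarily continuous, with $\psi\circ\rho_0(\g)=\rho_1(\g)\circ\psi$ for all $\g\in\G$; compare \cite{Ghy}. Such a map satisfies $\psi(s+1)=\psi(s)+1$. This is an equivalence relation, since $r\mapsto\sup\{s\ |\ \psi(s)\leq r\}$ is a semiconjugacy in the other direction.


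\section{The classification of minimal foliations}\label{sec:class}

Let $\boM$ be the set of transverse minimal foliations of $P$, with the topology of uniform convergence of the normal fields.

\begin{theorem}\label{thm:main}
Let $P$ be as in Subsection~\ref{subsec:notation}.
\begin{enumerate}
\item Each leaf of a minimal foliation of $P$ is either vertical or everywhere transverse to $\xi$. So $\boM$ is the set of minimal foliations without vertical leaves.
\item For every $\rho\in\boR$ there is a foliation $\boF_\rho\in\boM$ whose holonomy is semiconjugate to $\rho$. It is unique up to vertical translation.
\item Either every leaf of $\boF_\rho$ is dense in $P$, or $\boF_\rho$ consists of the vertical translates of a compact leaf. If all the orbits of $\rho$ are dense, the holonomy of $\boF_\rho$ is conjugate to $\rho$.
\item The holonomy induces a homeomorphism from $\boM/\S^1$ onto $\boR/\!\sim$.
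\end{enumerate}
\end{theorem}

Item~3 shows that semiconjugacy cannot be replaced by conjugacy in item~2. For instance, no leaf of a foliation in $\boM$ spirals towards a compact leaf.

When $P=M\times\S^1$, the foliations in $\boM$ which are invariant by $\S^1$ correspond to the actions by translations, that is, to $H^1(M,\R)$. They are the analogues of the foliations by parallel planes, and they form a very small part of $\boM$. Indeed, if $M$ has genus $\mathbf g$, then $\pi_1(M)$ maps onto a free group of rank $\mathbf g$. So any $\mathbf g$ increasing homeomorphisms of $\R$ commuting with the unit translation define an element of $\boR$.

We do not classify the minimal foliations which have vertical leaves.

In the next subsections we prove item~1, item~3 and the uniqueness in item~2. Existence and item~4 are proved in Section~\ref{sec:constr}. We first draw a consequence.

\begin{corollary}\label{cor:isotopy}
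Let $\boG$ be a foliation of a closed connected Riemannian manifold. If all its leaves are dense and it is transverse to a Killing field, then $\boG$ is carried to a minimal foliation by an isotopy of homeomorphisms.
\end{corollary}

\begin{proof}
The closure of the flow of the Killing field in the isometry group is a torus. So, after a small perturbation and a change of scale, we may assume that the field generates a circle action. By item~3, the leaves $v_s$ of $\boG$ and $u_s$ of $\boF_{\rho_\boG}$ can be labelled so that $\G$ acts in the same way on both sets of labels. The maps
\[
(x,v_s(x))\mapsto\big(x,(1-\lambda)v_s(x)+\lambda u_s(x)\big),\qquad\lambda\in[0,1],
\]
are homeomorphisms of $X$ commuting with $\G$, and they give the isotopy.
\end{proof}

\subsection{Vertical and transverse leaves}\label{subsec:vertical}

We prove item~1. For earlier work on Killing fields and smooth minimal foliations, see Oshikiri \cite{Osh}.

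Let $\boF$ be any minimal foliation of $P$. In a chart, write its plaques as $z=k(y,s)$ with $k(0,s)=s$. For $s<s'$, the positive function $k(\cdot,s')-k(\cdot,s)$ solves a uniformly elliptic linear equation. After shrinking the chart, the Harnack and Schauder estimates give
\[
k(\cdot,s')-k(\cdot,s)\geq C^{-1}(s'-s),\qquad \|k(\cdot,s')-k(\cdot,s)\|_{C^3}\leq C(s'-s).
\]
So the charts are bi-Lipschitz and $N$ is Lipschitz, as in Solomon \cite{Sol}.

For almost every $s$, the derivative $\partial_sk(y,s)$ exists at all points $y$ of a countable dense set. By the $C^3$ bound, it then exists in $C^2$. Its normal component is a positive solution $J$ of $\Delta J+qJ=0$ on the plaque, and the volume element of $P$ is $J\,dA\,ds$. A change of chart multiplies $J$ by a constant on almost every plaque. Hence
\[
Z=\nabla|\nu|-|\nu|\,\nabla\log J,
\]
with gradients taken along the leaves, is a bounded measurable vector field defined on all of $P$. On almost every plaque, Kato's inequality shows that
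\[
\Div(JZ)=J\,\big(\Delta|\nu|+q|\nu|\big)
\]
is a nonnegative measure.

Let $(\theta_i)$ be a finite smooth partition of unity subordinate to such charts. Integrating by parts on each plaque, we get
\[
\sum_i\int ds\int\theta_i\,\Div(JZ)=-\sum_i\int_P d\theta_i(Z)=0 .
\]
So each term vanishes. Thus, locally, on almost every plaque $|\nu|$ is a nonnegative Jacobi field, and it is positive or identically zero. By continuity, $\nu$ changes sign on no plaque. By the strong maximum principle, on each leaf $\nu$ vanishes everywhere or nowhere. This is item~1.

\subsection{Embedded entire graphs}

For later use, in this subsection $P$ is either as above, or $P=M\times\R$ with $X=\H^2\times\R$ and $\G=\pi_1(M)$.

\begin{proposition}\label{prop:leaf}
Let $u$ be an entire minimal graph such that each $\g\cdot u$ is equal to $u$ or disjoint from it. If $P=M\times\R$, assume that $|Du|$ is bounded. Then $u$ is a leaf of exactly one $\G$-invariant foliation of $X$ by entire minimal graphs. Moreover, one of the following holds:
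\begin{enumerate}
\item[(a)] the projection of $u$ is dense in $P$;
\item[(b)] the projection of $u$ is properly embedded, and the foliation consists of the graphs $u+c$, $c\in\R$.
\end{enumerate}
\end{proposition}

\begin{proof}
When $P$ is closed, each $\g\cdot u$ lies between $u+j$ and $u+j+1$ for some integer $j$. By Proposition~\ref{prop:gradient}, $|D(\g\cdot u)|$ is bounded on compact sets, uniformly in $\g$. So $|Du|$ is bounded in both cases.

Let $\boL$ be the closure of $\G\cdot u$ in $C^\infty_{loc}(B)$. Its elements are pairwise disjoint entire minimal graphs, and their union is closed in $X$. A component of the complement which lies between two graphs $v<v'$ of $\boL$ will be called a gap. Any other component lies above a highest graph or below a lowest one. This only happens for $P=M\times\R$, and the extreme graph is then $\G$-invariant, hence constant.

If $P=M\times\R$, let $\eta(t)$ be the piecewise linear function equal to $1$ for $|t|\leq R$ and to $0$ for $|t|\geq2R$. If $P$ is closed, let $\eta=1$.

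\begin{claim}\label{cl:gap}
The width $\delta=v'-v$ of a gap is constant.
\end{claim}

First, $\delta$ is bounded. If $P$ is closed, $\delta\leq1$. Suppose $P=M\times\R$. A $\G$-invariant gap lies between two constant graphs, and there is nothing to prove. Otherwise, each translate of the gap is moved upwards by some element of a fixed finite symmetric generating set of $\G$. The gradient bound then bounds the width of every translate over a compact fundamental domain, and so it bounds $\delta$.

Let $\G_0$ be the stabilizer of the gap. It preserves the graph $v$, so it acts freely and properly on $B$, and $B/\G_0$ is complete. The quotient of the gap by $\G_0$ injects in $P$. Comparing volumes, the function $\zeta=\eta\circ v$ satisfies
\[
\int_{B/\G_0}\delta\,\zeta^2\,d\mu<\infty,\qquad \int_{B/\G_0}\delta\,|\nabla\zeta|^2\,d\mu\leq\frac CR .
\]
The same holds with $\delta^2$ in place of $\delta$. By \eqref{eq:diff}, $\Div_\mu(a\nabla\delta)=0$. We multiply this equation by $\delta\zeta^2$ and by the square of a cut-off function on $B/\G_0$, which can then be removed since $\delta\zeta\in L^2$. This gives
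\[
\int\zeta^2|\nabla\delta|^2\,d\mu\leq C\int\delta^2|\nabla\zeta|^2\,d\mu\leq\frac CR .
\]
Letting $R\to\infty$ proves the claim.

We fill each component of the complement of $\boL$ with vertical translates of its boundary. This gives a $\G$-invariant foliation by entire minimal graphs containing $u$. If $\boL$ covers $X$, we are in case (a), and uniqueness is clear.

Otherwise $\boL$ contains a graph $v$ with discrete orbit: either $v$ is $\G$-invariant, or each $\g\cdot v$ has above it a gap of the same constant width. In the second case, Claim~\ref{cl:gap} applied to the orbit of $v$ shows that this orbit is $\{v+jc\ |\ j\in\Z\}$ for some $c>0$. In the first case, let $c>0$ be arbitrary. Let $\Omega$ be the quotient of $\{v\leq t\leq v+c\}$ by the stabilizer of $v$. It maps properly to $P$, and injectively on its interior.

Let $N$ be the normal of any $\G$-invariant foliation by entire minimal graphs containing $u$, and hence $v$. Let $N_0=\nabla(t-v)/W$ be the normal of the translates of $v$. Both are divergence free, and the field $(v+c-t)\eta^2(N_0-N)$ vanishes on $\partial\Omega$. By the divergence theorem,
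\[
\frac12\int_\Omega\eta^2\,W\,|N_0-N|^2=2\int_\Omega(v+c-t)\,\eta\,\langle\nabla\eta,N_0-N\rangle .
\]
Therefore $\int_\Omega\eta^2|N_0-N|^2\leq C\int_\Omega|\nabla\eta|^2\leq C/R$, and $N=N_0$ on $\Omega$. Using the action of $\G$, or the same argument below $v$ when $v$ is invariant, we get $N=N_0$ on $X$. So the foliation consists of the translates of $v$. In particular $u$ is one of them, and we are in case (b).
\end{proof}

\subsection{Uniqueness}

Let $P$ be closed again. The alternative in item~3 follows from Proposition~\ref{prop:leaf}.

Let $\boF^0,\boF^1\in\boM$ have leaves $u^0_s$ and $u^1_s$, and let $\psi$ be a semiconjugacy between their holonomies. Let $E\subset\R^2$ be the closure of the graph of $\psi$. The group $\G$ acts cocompactly on $B\times E$, and it preserves the continuous function
\[
(x,s,s')\mapsto u^1_{s'}(x)-u^0_s(x).
\]
This function attains its maximum $c$ at some point $(x,s,s')$. By the strong maximum principle, $u^1_{s'}=u^0_s+c$. So $\boF^1$ and $T(c)\boF^0$ have a common leaf, and they coincide by Proposition~\ref{prop:leaf}. This is the uniqueness in item~2.

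Assume now that all the orbits of $\rho$ are dense, and let $\psi$ be a semiconjugacy from $\rho$ to the holonomy of $\boF\in\boM$. The set where $\psi$ is not locally constant is closed, invariant and nonempty. So it is $\R$, and $\psi$ is strictly increasing. It cannot send a dense orbit into a discrete one, so the leaves of $\boF$ are not compact. Hence they are dense. The invariant set $\psi(\R)$ is then dense, and $\psi$ is a homeomorphism. This completes item~3.


\section{Minimal foliations with prescribed holonomy}\label{sec:constr}

We fix $\rho\in\boR$. A family of entire graphs $(u_s)_{s\in\R}$ is called \emph{equivariant} if $\g\cdot u_s=u_{\rho(\g)(s)}$ for all $\g$ and $s$. In particular $u_{s+1}=u_s+1$.

\subsection{The foliations $\boF_\eps$}

We begin with a foliation which has no geometric property. Let $\underline s$ be the constant graph of height $s$, and set
\[
f_s=\sum_{\g\in\bar\G}\chi_\g\ \big(\g\cdot\underline{\rho(\g)^{-1}(s)}\big).
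\]
The graph in parentheses depends only on the class of $\g$ in $\bar\G$, and the sum is a locally finite convex combination. The family $(f_s)$ is equivariant, strictly increasing in $s$, and continuous in $C^\infty_{loc}(B)$. By cocompactness, $Df_s$ and all its covariant derivatives are bounded, uniformly in $s$. These bounds are also locally uniform in $\rho$. Let $\Lambda=\sup_s\sup_B|H[f_s]|$.

Let $\eps\in(0,1]$. By Appendix~\ref{app:penalized}, for each $s$ the equation
\begin{equation}\label{eq:penal}
H[u]+\eps(u-f_s)=0
\end{equation}
has a unique solution $u=u^\eps_s$ such that $u-f_s$ is bounded in $C^{2,\alpha}$. It satisfies $\eps|u_s^\eps-f_s|\leq\Lambda$, and it increases strictly with $s$.

For fixed $\eps$, the estimates of the appendix are uniform in $s$. So, by uniqueness, the family $(u^\eps_s)$ is equivariant and continuous in $C^\infty_{loc}(B)$. It is therefore a transverse foliation $\boF_\eps$ of $P$, whose mean curvature satisfies $|H|\leq\Lambda$.

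\subsection{The area estimate}\label{subsec:area}

In this subsection we drop the index $\eps$ from $u_s^\eps$. Constants are independent of $\eps$ and $s$.

The function $w(x,s)=u_s(x)-f_s(x)$ on $B\times\R$ is invariant by $\G$, and in particular $1$-periodic in $s$. If $s\leq s'\leq s+1$, both $u_{s'}-u_s$ and $f_{s'}-f_s$ take their values in $[0,1]$. So $\varphi(x)=\sup_sw(x,s)$ is a bounded $\bar\G$-invariant function on $B$, and
\begin{equation}\label{eq:phi}
|w(x,s)-\varphi(x)|\leq1 .
\end{equation}
At this point we only know that $|\varphi|\leq\Lambda/\eps$.

\begin{claim}\label{cl:area}
For every compact set $K\subset B$, the area of the graph $u_s$ over $K$ is at most $C_K$.
\end{claim}

\begin{proof}
Let $N$ and $H$ be the normal and the mean curvature of $\boF_\eps$. We apply the divergence theorem to $\chi N$ in the region between the graphs $f_s$ and $u_s$, counted with its sign. Since $N$ is the unit normal of $u_s$ and $|N|=1$ along $f_s$, \eqref{eq:div} gives
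\begin{equation}\label{eq:flux}
\int_{u_s}\chi\,dA\leq\int_{f_s}\chi\,dA+\int_B\int_{f_s(x)}^{u_s(x)}\big(\chi H+d\chi(N)\big)\,dt\,d\mu .
\end{equation}

Let $\bar H(x)$ be the mean of $H(x,t)$ over $t\in[0,1]$, and let $\bar N(x)\in T_xB$ be the mean of the projection of $N(x,t)$. The last integrand in \eqref{eq:flux} is bounded and $1$-periodic in $t$. By \eqref{eq:phi}, its integral from $f_s(x)$ to $u_s(x)$ differs by a bounded amount from $\varphi(x)$ times its mean. Hence
\[
\int_{u_s}\chi\,dA\leq C+\int_B\chi\,\varphi\bar H\,d\mu+\int_Bd\chi(\varphi\bar N)\,d\mu .
\]
The field $\varphi\bar N$ is $\bar\G$-invariant, so the last integral is zero by \eqref{eq:unfold}. By \eqref{eq:penal}, $H=-\eps w$. So $|\bar H+\eps\varphi|\leq\eps$, and
\[
\varphi\bar H\leq\eps\,(|\varphi|-\varphi^2)\leq\frac14 .
\]
Thus $\int_{u_s}\chi\,dA\leq C$ for all $s$. By equivariance, the same holds with any $\chi_\g$ in place of $\chi$. Finitely many of these functions have sum $1$ on $K$.
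\end{proof}

\begin{claim}\label{cl:bounds}
We have $|Du_s|\leq C$ and $|u_s-f_s|\leq C$ on $B$.
\end{claim}

\begin{proof}
Since $|H|\leq\Lambda$, the monotonicity formula gives $r_0,c_0>0$ such that the graph $u_s$ has area at least $c_0$ in each ball of radius $r_0$ centered on it. If $u_s$ has oscillation $m$ on a compact connected set $K$, there are at least $m/C$ disjoint such balls centered over $K$. By Claim~\ref{cl:area}, applied to a neighborhood of $K$, $m$ is bounded.

Proposition~\ref{prop:gradient}, with $g=\eps(f_s-t)$, now bounds $|Du_s|$ on compact sets. By equivariance, it is bounded on $B$. So $w$ is uniformly Lipschitz in $x$. By \eqref{eq:phi} and cocompactness, $w$ has bounded oscillation on $B\times\R$. Finally $\int_PH=0$ by \eqref{eq:div}, so $w=-H/\eps$ vanishes somewhere.
\end{proof}

\subsection{The limit foliation}\label{subsec:limit}

By Claim~\ref{cl:bounds}, the functions $u^\eps_s-f_s$ are bounded together with all their derivatives, and $|H[u^\eps_s]|\leq C\eps$.

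We regard $\boF_\eps$ as a closed subset of the separable metric space $C^\infty_{loc}(B)$. Along a sequence $\eps_j\to0$, these sets converge in the sense of Kuratowski to a closed set $\boF$. Its elements are entire minimal graphs. It is $\G$-invariant, and through each point of $X$ there passes an element of $\boF$. Any two elements are limits of ordered graphs, so they are disjoint or equal. By compactness, the element through $(x_0,r)$ depends continuously on $r$. Hence $\boF\in\boM$.

The functions $s\mapsto u^{\eps_j}_s(x_0)$ are increasing and locally uniformly bounded. By Helly's theorem, we may assume that they converge pointwise to a nondecreasing function $\psi$. Then $u^{\eps_j}_s$ converges to the leaf of $\boF$ through $(x_0,\psi(s))$. Equivariance passes to the limit and gives $\psi\circ\rho(\g)=\rho_\boF(\g)\circ\psi$. We have proved the existence part of item~2.

\begin{proposition}\label{prop:exist}
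For every $\rho\in\boR$ there is a transverse minimal foliation of $P$ whose holonomy is semiconjugate to $\rho$.
\end{proposition}

\subsection{Continuous dependence}

We now prove item~4. We already know that the holonomy induces a bijection from $\boM/\S^1$ to $\boR/\!\sim$.

If $\boF_j\to\boF$ in $\boM$, the leaves of $\boF_j$ have uniformly bounded slope. Their limits are graphs orthogonal to the normal field of $\boF$. This field is Lipschitz by Subsection~\ref{subsec:vertical}, so the limits are leaves of $\boF$. Hence $\rho_{\boF_j}\to\rho_\boF$.

Conversely, let $\rho_j\to\rho$ in $\boR$. Let $\psi_j$ be a semiconjugacy from $\rho_j$ to the holonomy of $\boF_j=\boF_{\rho_j}$. After a vertical translation, $\psi_j(0)=0$. The leaves $u_s$ of $\boF_j$ through the points $(x_0,\psi_j(s))$ form a nondecreasing equivariant family, so \eqref{eq:phi} holds for them. The proofs of Claim~\ref{cl:area} and of the gradient bound in Claim~\ref{cl:bounds} apply, with $N$ the normal of $\boF_j$ and $H=0$. The constants do not depend on $j$. Every leaf of $\boF_j$ lies between $u_i$ and $u_i+1$ for some integer $i$, so by Proposition~\ref{prop:gradient} all the leaves have uniformly bounded slope.

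As in Subsection~\ref{subsec:limit}, every subsequence has a further subsequence along which $\boF_j\to\boF$ in $\boM$ and $\psi_j\to\psi$ pointwise. The identity $\psi(\rho(\g)(s))=\rho_\boF(\g)(\psi(s))$ holds whenever $\psi$ is continuous at $\rho(\g)(s)$. So the right-continuous version of $\psi$ is a semiconjugacy, and $\boF$ is a translate of $\boF_\rho$. Thus $\boF_{\rho_j}\to\boF_\rho$ in $\boM/\S^1$. This completes the proof of Theorem~\ref{thm:main}.


\section{Minimal surfaces in quotients of $\H^2\times\R$ and $\tSL$}\label{sec:examples}

\subsection{Dense minimal planes in $M\times\R$}

Fix $\ell>0$, and let $P=M\times(\R/\ell\Z)$ with the product metric. Then $\G=\pi_1(M)\times\Z$.

DeBlois and Kent \cite{DeKe} proved that the faithful representations are dense in $\mathrm{Hom}(\pi_1(M),\PSL)$. The Euler number is locally constant on this space, so there is a faithful representation $\sigma$ with Euler number $0$. It is not discrete, since a discrete faithful representation has Euler number $\pm\chi(M)\neq0$. Its image is not virtually solvable, so it is dense in $\PSL$.

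As its Euler number vanishes, $\sigma$ lifts to $\tilde\sigma:\pi_1(M)\to\tSL$. The group $\tSL$ acts transitively on $\R$ by analytic diffeomorphisms, and its center acts by the integer translations. So
\[
\rho(\g,j)(s)=\tilde\sigma(\g)(s)+j
\]
defines an element of $\boR$, whose image is dense in $\tSL$. The commutator subgroup of this image is dense too, since $\tSL$ is perfect, and it is contained in the image of $\tilde\sigma$. Thus all the orbits of $\tilde\sigma$ are dense in $\R$.

By Theorem~\ref{thm:main}, $\rho$ is conjugate to the holonomy of a minimal foliation of $P$. We lift this foliation to $M\times\R$. The leaf with label $s$ is the quotient of an entire minimal graph of $\H^2\times\R$ by the stabilizer of $s$ in $\pi_1(M)$. It has the following properties.
\begin{itemize}
\item It is complete and embedded, and it has bounded curvature. It is area minimizing, since the unit normal of the foliation is divergence free.
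\item It is dense in $M\times\R$, since the orbit of $s$ under $\tilde\sigma$ is dense.
\item It is a plane or an annulus. Indeed, $\sigma$ embeds the stabilizer of $s$ in a solvable subgroup of $\PSL$, and a solvable subgroup of $\pi_1(M)$ is trivial or infinite cyclic. A nontrivial element has a discrete set of fixed points, so the stabilizer is trivial except for countably many $s$.
\item It has infinite total curvature. By the Gauss equation its curvature is at most $-\langle N,\xi/|\xi|\rangle^2$, which is bounded away from $0$, and its area is infinite.
\end{itemize}

\begin{theorem}\label{thm:MxR}
Let $M$ be a closed orientable hyperbolic surface and $\ell>0$. There is a foliation of $M\times\R$ by complete embedded area minimizing surfaces of bounded curvature, invariant by the vertical translation of length $\ell$, in which every leaf is dense and has infinite total curvature. All but countably many leaves are planes, and the others are annuli.
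\end{theorem}

The density of these surfaces cannot be avoided. Let $\Sigma\subset M\times\R$ be a complete connected embedded minimal surface whose normal stays away from the horizontal. It covers $M$, so its lifts are entire graphs of bounded slope, and Proposition~\ref{prop:leaf} applies. In case (b), $\g\mapsto\g\cdot u-u$ is a homomorphism from $\pi_1(M)$ onto a discrete subgroup of $\R$. So $\Sigma$ is then a slice or an infinite cyclic cover of $M$. This gives the following description.

\begin{proposition}
A complete connected embedded minimal surface in $M\times\R$ with $\inf|\nu|>0$ is either:
\begin{enumerate}
\item a horizontal slice; or
\item a properly embedded surface of infinite genus, invariant by a vertical translation; or
\item a dense leaf of a minimal foliation of $M\times\R$.
\end{enumerate}
In particular, if it has finite topology and is not a slice, it is dense.
\end{proposition}

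\subsection{Circle bundles and rational homology spheres}

Let $P$ be the oriented circle bundle over $M$ with Euler number $e$, with any metric invariant by the circle action. This includes the locally homogeneous metrics, modelled on $\H^2\times\R$ for $e=0$ and on $\tSL$ otherwise. By the Milnor--Wood theorem \cite{Woo}, $\boR$ is nonempty if and only if $|e|\leq|\chi(M)|$. The vertical leaves of a foliation form a closed set. They cannot fill $P$, because $M$ has no foliation by curves. So a minimal foliation with dense leaves has no vertical leaf, and Theorem~\ref{thm:main} gives the following.

\begin{proposition}
The bundle $P$ has a minimal foliation without vertical leaves if and only if $|e|\leq|\chi(M)|$. Up to the circle action, its minimal foliations with all leaves dense correspond bijectively to the conjugacy classes of elements of $\boR$ with all orbits dense.
\end{proposition}

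Finally, let $P$ be an oriented rational homology sphere which is Seifert fibered over $\S^2$ and has infinite fundamental group. It is irreducible, and its fibers are the orbits of a circle action and have infinite order. We take any invariant metric, for instance a locally homogeneous one.

A co-oriented minimal foliation of $P$ has no vertical leaf. To see this, let $\omega$ be the average under the circle action of the closed continuous $2$-form $\iota_N\mathrm{vol}$. The form $\iota_\xi\omega$ is closed, so it is the differential of a $C^1$ function $F$. A vertical leaf is invariant by the circle action, so $\omega$ restricts to its area form, and $F$ has no critical point on it. But $F$ attains a maximum on the union of the vertical leaves, which is compact. So this union is empty.

By Theorem~\ref{thm:main}, $P$ has a co-oriented minimal foliation if and only if $\boR\neq\emptyset$. If $P$ is not an L-space in the sense of Heegaard Floer homology, it has a transverse foliation by Lisca and Stipsicz \cite{LiSt}, so $\boR\neq\emptyset$. Conversely, if $\boR\neq\emptyset$, then $\pi_1(P)$ acts nontrivially on the line. It is then left-orderable \cite{BRW}, and a Seifert manifold with left-orderable fundamental group is not an L-space \cite{BGW}.

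\begin{proposition}
Let $P$ be an oriented rational homology sphere, Seifert fibered over $\S^2$, with infinite fundamental group and with a metric invariant by the circle action. Then $P$ has a co-oriented minimal foliation if and only if it is not an L-space. In that case, Theorem~\ref{thm:main} describes all of them.
\end{proposition}


\appendix

\section{The interior gradient estimate}\label{app:gradient}

We prove Proposition~\ref{prop:gradient} by the method of Korevaar \cite{Kor}. We identify $U$ with the unit ball and assume $m\geq1$. The symbols $\nabla^\Sigma$ and $\Delta$ refer to the graph $\Sigma$, and $C$ depends only on $U$ and $\Lambda$.

We have $\xi^\top(H)=\partial_tg-\nu\,dg(N)\leq\Lambda\nu$. So \eqref{eq:jacobi} gives $\Delta\nu\leq C\nu$.

Consider the function
\[
\phi(x,t)=1-|x|^2+\frac{t-\sup_Uu}{2m}.
\]
On $\Sigma$ we have $\phi\leq1$. Moreover $\phi\leq0$ over $\partial U$ and $\phi\geq1/2$ over the center. The ambient gradient and Hessian of $\phi$ are bounded and $|H|\leq\Lambda$, so $|\Delta\phi|\leq C$.

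Let $k\geq1$ and $\beta=e^{k\phi}-1$. The function $\beta/\nu$ has a positive maximum at an interior point $p$ of $\Sigma$. At this point
\[
e^{k\phi}\big(k^2|\nabla^\Sigma\phi|^2+k\Delta\phi\big)=\Delta\beta\leq\frac\beta\nu\,\Delta\nu\leq Ce^{k\phi},
\]
so $|\nabla^\Sigma\phi|^2\leq C/k$. On the other hand
\[
\frac1{2m}=d\phi(\xi)=\langle\nabla^\Sigma\phi,\xi\rangle+\nu\,d\phi(N)\leq C|\nabla^\Sigma\phi|+C\nu .
\]
We fix $k$ so large that the first term on the right is at most $1/(4m)$ at $p$. Then $\nu(p)\geq1/(4Cm)$, so $\beta/\nu\leq4Cme^k$ on $\Sigma$. Over the center this gives $W=1/\nu\leq4Cme^k/(e^{k/2}-1)$, as required.


\section{The penalized equation}\label{app:penalized}

Since $B$ has a cocompact group of isometries, it has bounded geometry. We denote by $C^{k,\alpha}_b$ the spaces of functions whose local $C^{k,\alpha}$ norms are uniformly bounded.

Let $\eps>0$ and $Lw=-\Div_\mu(a\nabla w)+\eps w$, where $a$ is uniformly positive and of class $C^{1,\alpha}_b$. Every $w\in C^{2,\alpha}_b$ satisfies
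\begin{equation}\label{eq:max}
\inf Lw\leq\eps w\leq\sup Lw .
\end{equation}
To see this, take a proper positive function $r$ on $B$ with bounded first and second derivatives. Evaluate $Lw$ at a maximum of $w-\kappa r$ and at a minimum of $w+\kappa r$, and let $\kappa\to0$. Solving Dirichlet problems on an exhaustion of $B$ and using the Schauder estimates, we see that $L:C^{2,\alpha}_b\to C^{0,\alpha}_b$ is an isomorphism.

Let $f$ be an entire graph such that $Df$ and all its derivatives are bounded, and let $|H[f]|\leq\Lambda$. For $\lambda\in[0,1]$ we consider the problem
\[
H[u]+\eps(u-f)=(1-\lambda)H[f],\qquad u-f\in C^{2,\alpha}_b .
\]
For $\lambda=0$ it has the solution $u=f$. Its linearization is an operator of the form $L$, so the set of $\lambda$ for which it has a solution is open.

By \eqref{eq:diff}, a solution satisfies $L(u-f)=-\lambda H[f]$ for some such operator. So $\eps|u-f|\leq\Lambda$ by \eqref{eq:max}. Proposition~\ref{prop:gradient} applies with $g=\eps(f-t)+(1-\lambda)H[f]$, and by cocompactness it bounds $|Du|$ on $B$. Interior estimates then bound all the derivatives of $u-f$, in terms of $\eps$ and of the bounds on $f$ only. So the set of $\lambda$ is also closed, and there is a solution for $\lambda=1$.

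Finally, let $u$ and $u'$ be solutions for $\lambda=1$ associated with $f$ and $f'$, where $f'-f$ is bounded. By \eqref{eq:diff}, $L(u'-u)=\eps(f'-f)$. If $f\leq f'$, then $u\leq u'$ by \eqref{eq:max}; in particular the solution is unique. If $f<f'$, then $u<u'$, because $L(u'-u)\leq0$ at a zero of the nonnegative function $u'-u$.


\end{document}
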